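\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\RA}{\mathrm{RA}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cs}{$\mathrm{C}^*$-al\-ge\-bra}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Finitely generated infinite groups can have\\ AF group $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finitely generated, residually finite, amenable group embeds into a finitely generated simple group whose group \Cs{} is an AF-algebra. In particular, a group with an AF group \Cs{} need not be locally finite, which answers a question attributed to Effros.
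\end{abstract}

\section{Introduction}

The \Cs{} of a countable locally finite group is an AF-algebra. Whether the converse holds is an old question, usually attributed to Effros; see \cite{Kan,Sca,Mou} for the problem and its variants. We show that the converse fails, even for finitely generated simple groups.

The groups whose reduced \Cs{} \emph{embeds} into an AF-algebra are known. Rosenberg's theorem forces such a group to be amenable. Ozawa, R{\o}rdam and Sato, \cite{ORS}, brought classification theory to bear on the problem and obtained an embedding for all countable elementary amenable groups. Tikuisis, White and Winter, \cite{TWW}, extended this to all countable amenable groups, and Schafhauser, \cite{Sch}, showed that the universal UHF-algebra can always serve as the target.

For the question of when $C^*(G)$ is \emph{itself} AF, the earlier results known to us all point towards local finiteness, and they only use real rank zero. Kaniuth, \cite{Kan}, showed that a nilpotent group whose \Cs{} has real rank zero is locally finite. Scarparo, \cite{Sca}, showed that a finitely generated elementary amenable group with this property is finite. Moutzouris, \cite{Mou}, showed that if $G$ is amenable and $C^*(G)$ has real rank zero, then every elementary amenable normal subgroup of finite Hirsch length is locally finite.

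Our main result, Theorem~\ref{main}, says that every finitely generated, residually finite, amenable group $H$ is contained in a finitely generated simple group $G$ such that $C^*(G)$ is AF. Thus for these groups $H$ the AF-embedding of $C^*(H)$ can be induced by an inclusion of groups. One may take for $H$ the integers, any polycyclic group, or Grigorchuk's group. We also find a group $V$ between $H$ and $G$ whose \Cs{} is isomorphic to that of a locally finite group. The group $V$ is elementary amenable when $H$ is, so Scarparo's theorem does not extend to infinitely generated groups with ``locally finite'' in place of ``finite''.

We do not exhibit the finite-dimensional subalgebras of $C^*(G)$. As in \cite{ORS}, we combine Bernoulli shifts with classification, but here the Bernoulli shifts are built into the group and classification is applied to the augmentation ideal. In Section~\ref{sec:overgroups} we show that odd and torsion classes in $\K$-theory can be killed by enlarging a residually finite amenable group. In Section~\ref{sec:limit} we carry out infinitely many such enlargements without increasing the number of generators. In Section~\ref{sec:ideal} we prove that the augmentation ideal of the resulting group is simple and has a monotracial $\cZ$-stable corner.

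Several ingredients have precedents. Repeated regular embeddings go back to P.\ Hall, \cite{Hall}, and locally finite groups with just-infinite \Cs s were found in \cite{BGS}. Encoding generators in sparsely supported elements of a wreath product is an idea of B.\ H.\ and H.\ Neumann, \cite{NN}. Kionke and Schesler, \cite{KS}, embedded every finitely generated, residually finite, amenable group into a finitely generated simple amenable group, and Section~\ref{sec:limit} is related in spirit to their telescopes. Acyclic groups are used to control the $\K$-theory of crossed products in \cite{CHS}.

\section{Residually finite overgroups}\label{sec:overgroups}

All groups are countable and discrete, $C^*(G)$ denotes the full group \Cs, and $[x,y]=xyx^{-1}y^{-1}$. If $\Gamma$ acts on a set $\Omega$, then $K\wr_\Omega\Gamma=(\bigoplus_\Omega K)\rtimes\Gamma$. We omit $\Omega$ when $\Gamma=\Alt(\Omega)$ or when $\Gamma$ acts on itself by left translation. For $k\in K$, we write $k^{(\omega)}$ for the function with value $k$ at $\omega$ and $1$ elsewhere, and, if $\Omega$ is finite, $\underline{k}$ for the constant function.

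Let $V\le K$, and let $v\mapsto\bar v$ be a homomorphism of $V$ onto a finite group $Q$. The \emph{diagonal embedding} is the map
\[
\iota\colon V\to K\wr Q,\qquad \iota(v)=\underline{v}\,\bar v .
\]
It factors through the subgroup $K\times Q$.

\begin{lemma}\label{shapiro}
If $F\le V$ is finite and $v\mapsto\bar v$ is injective on $F$, then there is $a\in K^Q$ such that $\iota(f)=a\bar fa^{-1}$ for all $f\in F$.
\end{lemma}

\begin{proof}
The action of $F$ on $Q$ is free. Put $a(\bar fq)=f$, where $q$ runs through a set of orbit representatives. Then $a(x)a(\bar f^{-1}x)^{-1}=f$ for all $x\in Q$.
\end{proof}

\begin{definition}
Let $\RA$ be the class of finitely generated, residually finite, amenable groups. Let $\RA_0$ consist of the infinite groups in $\RA$ which are ICC (all nontrivial conjugacy classes are infinite) and are generated by finitely many copies of $\Alt(5)$.
\end{definition}

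\noindent
Groups in $\RA_0$ are perfect. Recall that a group $M$ is \emph{binate} if, for each finitely generated $N\le M$, there are $t\in M$ and a homomorphism $\psi\colon N\to M$, whose image commutes with $N$, such that
\begin{equation}\label{eq:binate}
h\psi(h)=t^{-1}\psi(h)t,\qquad h\in N.
\end{equation}
Binate groups are \emph{acyclic}, i.e., they have the integral homology of a point, \cite{Ber,Var}.

\begin{lemma}\label{acyclic}
Every $N\in\RA$ is contained in the commutator subgroup of a group in $\RA$, and in an acyclic group which is an increasing union of groups in $\RA$.
\end{lemma}

\begin{proof}
It suffices to find $N'\in\RA$ containing $N$ in which $\psi$ and $t$ as above exist. Indeed, \eqref{eq:binate} gives $N\le[N',N']$, and iteration gives a binate group.

Let $Q_k$, $k\ge1$, be the quotients of $N$ by a decreasing sequence of finite-index normal subgroups with trivial intersection. Embed $Q_k^{k+1}$, with coordinates numbered $0,\dots,k$, into $F_k=\Sym(Q_k^{k+1})$ by left translation. For $0\le j\le k$, let $\psi_{k,j}(h)\in Q_k^{k+1}$ have entry $\bar h$ in the coordinates $j,\dots,k$ and $1$ in the others. The map
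\[
(x_0,\dots,x_{k-1},x_{k-1})\mapsto(1,x_0,\dots,x_{k-1})
\]
is an isomorphism between two freely acting subgroups of $F_k$, so it is implemented by some $t_k\in F_k$. Thus $t_k\psi_{k,j}(h)t_k^{-1}=\psi_{k,j+1}(h)$ for $j<k$.

In $\prod_kF_k$, put $t=(t_k)_k$, $\psi_0(h)=(\psi_{k,0}(h))_k$ and $\psi_j(h)=t^j\psi_0(h)t^{-j}$. The group $N'=\langle\psi_0(N),t\rangle$ is finitely generated and residually finite. Modulo the locally finite group $\bigoplus_kF_k$, the group generated by $\psi_0(N),\dots,\psi_r(N)$ is a subquotient of $N^{r+1}$. Hence the normal closure of $\psi_0(N)$ is amenable, and so is $N'$. Finally, $h\mapsto\psi_0(h)\psi_1(h)^{-1}=((\bar h,1,\dots,1))_k$ embeds $N$ into $N'$, and $\psi=\psi_1$ is as required.
\end{proof}

\begin{lemma}\label{RAzero}
Every group in $\RA$ embeds into a group in $\RA_0$. If $K\in\RA_0$ and $5\le|\Omega|<\infty$, then $K\wr\Alt(\Omega)$ belongs to $\RA_0$ and is normally generated by any element outside $K^\Omega$.
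\end{lemma}

\begin{proof}
Let $N\in\RA$ and choose an infinite $N'\in\RA$ with $N\le[N',N']$. The group $J=(\Z/2)\wr N'$ is ICC, and it belongs to $\RA$ by \cite{Gru}. Let $K\le J\wr\Alt(5)$ be generated by $\Alt(5)$ and its conjugates by the elements $s^{(1)}$, where $s$ runs through a finite generating set of $J$. Then $K$ contains $s^{(i)}(s^{-1})^{(j)}$ for all $i\ne j$. So $K\cap J^5$ projects onto $J$ in each coordinate, and $K$ contains
\[
\big[s^{(1)}(s^{-1})^{(2)},\,r^{(1)}(r^{-1})^{(3)}\big]=[s,r]^{(1)}
\]
for all generators $s,r$. It follows that $K\supseteq[J,J]^5$, and in particular $N$ embeds into $K$. A nontrivial element of $K\cap J^5$ has infinitely many conjugates, since $J$ is ICC. If $x\in K$ moves the index $i$, then its conjugates by $k^{(i)}$, $k\in[J,J]$, are distinct. Hence $K\in\RA_0$.

The same two observations show that $K\wr\Alt(\Omega)$ is ICC for $K\in\RA_0$, and the other conditions are clear. If $x$ moves $\omega$, then the normal closure of $x$ contains $[[x,k^{(\omega)}],l^{(\omega)}]=[k^{-1},l]^{(\omega)}$ for all $k,l\in K$. It therefore contains $K^\Omega$, and $\Alt(\Omega)$ is simple.
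\end{proof}

\noindent
We shall use the equivariant homology theory $\K^\Gamma_*$ of Davis and L\"uck, \cite{DL,LR}, for amenable groups $\Gamma$. It satisfies $\K^\Gamma_*(\Gamma/\Lambda)=\K_*(C^*(\Lambda))$, it is natural for inclusions of groups, and $\K^\Gamma_*(Y)\cong\K_*^{\Gamma/N}(Y/N)$ if the normal subgroup $N$ acts freely on $Y$. By the Higson--Kasparov theorem, \cite{HK}, the assembly map $\K^\Gamma_*(\underline{E}\Gamma)\to\K_*(C^*(\Gamma))$ is an isomorphism, where $\underline E\Gamma$ is the universal proper $\Gamma$-CW complex. All $\K$-theory classes below are homogeneous.

\begin{proposition}\label{kill}
Let $V\in\RA$ and $x\in\K_*(C^*(V))$. There is $K\in\RA$ containing $V$ such that the following holds for every finite quotient $Q$ of $V$. The image of $x$ under $V\to K\times Q$, $v\mapsto(v,\bar v)$, comes from the $\K_0$-group of a finite subgroup of $K\times Q$, and it is zero if $x$ has odd degree or finite order.
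\end{proposition}

\begin{proof}
The class $x$ comes from $\K^V_*(X)$ for a cocompact subcomplex $X\subseteq\underline EV$. The image $\mathcal X$ of $\K^V_*(X)$ in $\K_*(C^*(V))$ is finitely generated. Since $X$ has only finitely many conjugacy classes of stabilizers, all finite, there is a finite quotient $F$ of $V$ into which they all inject. Take an acyclic group $M\ge V$ as in Lemma~\ref{acyclic}, and embed $V$ diagonally into $\Gamma=M\wr F$.

We claim that $\mathcal X$ is mapped into the image of $\K_0(C^*(F))$ in $\K_*(C^*(\Gamma))$. Let $Y=(EM)^F$, with its natural $\Gamma$-action. For $C\le F$, the fixed-point set $Y^C\cong(EM)^{F/C}$ is contractible. By Lemma~\ref{shapiro}, each stabilizer of $X$ is conjugate in $\Gamma$ to a subgroup of $F$. Hence there is a $V$-map $X\to Y$, and the image of $\mathcal X$ comes from
\[
\K_*^\Gamma(Y)\cong\K^F_*\big((BM)^F\big).
\]
All fixed-point sets $(BM)^{F/C}$ of the $F$-space $(BM)^F$ are acyclic. Its suspension therefore has contractible fixed-point sets and is $F$-contractible. So $\K^F_*((BM)^F)$ is the image of the $\K^F_*$-homology of the diagonal base point, which is $\K_0(C^*(F))$. This proves the claim.

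By continuity of $\K$-theory, the claim remains true with $\Gamma$ replaced by $K=M_0\wr F$, for some $M_0\in\RA$ with $V\le M_0\le M$. Now let $Q$ be any finite quotient of $V$, and let it act trivially on $X$. The image of $x$ in $\K_*(C^*(V\times Q))$ comes from $\K_*^{V\times Q}(X)=\K^V_*(X)\otimes\K_0(C^*(Q))$, so it lies in $\mathcal X\otimes\K_0(C^*(Q))$. Its image in $\K_*(C^*(K\times Q))$ therefore comes from $\K_0(C^*(F\times Q))$. This group is free abelian and concentrated in degree zero, and it injects into $\K_0(C^*(K\times Q))$ because $K$ retracts onto $F$.
\end{proof}

\noindent
The next lemma is a case of the computations in \cite{Li,CEKN}. We recall the argument.

\begin{lemma}\label{wreathK}
Let $V$ be amenable, let $P\le V$ and $B$ be finite groups, and put $W=B\wr_{V/P}V$. Every class in $\K_*(C^*(W))$ of odd degree or finite order comes from $\K_*(C^*(V))$.
\end{lemma}

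\begin{proof}
Put $\Omega=V/P$, and write $C^*(B)=\C p\oplus J$, where $J$ is the augmentation ideal. Let $\mathcal F$ be the set of finite subsets of $\Omega$. Consider the $V$-equivariant $*$-homomorphism
\[
\bigoplus_{Z\in\mathcal F}J^{\otimes Z}\to C^*(B)^{\otimes\Omega}\otimes\mathcal K(\ell_2(\mathcal F)),\qquad J^{\otimes Z}\ni a\mapsto(a\otimes1)\otimes e_{Z,Z}.
\]
Let $C\le V$ be finite and let $\Omega_0\subseteq\Omega$ be finite and $C$-invariant. Then $C^*(B)^{\otimes\Omega_0}=\bigoplus_{Z\subseteq\Omega_0}J^{\otimes Z}\otimes p^{\otimes(\Omega_0\setminus Z)}$, and the induced map in $C$-equivariant $\K$-theory is unitriangular with respect to $|Z|$. Letting $\Omega_0$ increase, we see that our map is an isomorphism in $C$-equivariant $\K$-theory for each finite $C$. By \cite{CEO} and \cite{HK}, it induces an isomorphism between the $\K$-groups of the crossed products by $V$. The summand $Z=\emptyset$ gives the inclusion $C^*(V)\subseteq C^*(W)$. Every other orbit in $\mathcal F$ has finite stabilizers, and so contributes an algebra which is Morita equivalent to a finite-dimensional one.
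\end{proof}

\section{A limit of wreath products}\label{sec:limit}

From now on $B=\Alt(5)\times\Alt(5)$. Call $(V,P)$ an \emph{admissible pair} if $V\in\RA_0$ and $P$ is a finite subgroup whose centralizer in $V$ contains infinitely many involutions. A \emph{window} is a finite set $E\subseteq V$ with $1\in E=E^{-1}=PEP$. Put
\[
W_E(V,P)=\big\langle V,B\bigm|[B,P]=1,\ [B,vBv^{-1}]=1\text{ for }v\in E\setminus P\big\rangle .
\]
The direct limit of these groups over all windows is the amenable group $W(V,P)=B\wr_{V/P}V$. Each of them retracts onto $V$ by killing $B$.

The following proposition allows us to enlarge $V$ while hiding the new generators in $B$. Note that a perfect group acts on each of its finite quotients by even permutations.

\begin{proposition}\label{absorb}
Let $(V,P)$ be admissible, let $E$ be a window, let $V\le K\in\RA_0$, and let $C\le K$ be finite. There is a finite quotient $Q$ of $V$, into which $E$ injects, with the following property. Embed $V$ diagonally into $V'=K\wr\Alt(Q)$. Then there are a finite subgroup $P'\le V'$ and embeddings $\beta\colon B\to P'$ and $\gamma\colon C\to P'$ such that:
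\begin{enumerate}
\item The pair $(V',P')$ is admissible, and $P'\cap E=P$.
\item The group $\beta(B)$ commutes with $P$. The groups $v\beta(B)v^{-1}$, $vP\in E/P$, and $v\gamma(C)v^{-1}$, $v\in E$, generate their direct product $\Lambda$. Moreover $\Lambda\le P'$ and $\Lambda\cap E=\{1\}$.
\item The formulas $v\mapsto v$ and $b\mapsto\beta(b)b$ define a surjective homomorphism $\varphi\colon W_E(V,P)\to W(V',P')$.
\end{enumerate}
\end{proposition}

\begin{proof}
We say that $a\pi\in K\wr\Alt(Q)$ is \emph{supported} in $Z\subseteq Q$ if $\pi(q)=q$ and $a(q)=1$ for all $q\notin Z$. Elements with disjoint supports commute. Conjugation by $v\in V$ moves the support $Z$ to $\bar vZ$, and it sends a permutation $\pi$ to $\bar v\pi\bar v^{-1}$.

Fix generators $s_1,\dots,s_d$ of $V$ and five-element sets $S_i\subseteq V$ containing $1$ and $s_i$, and put $S=\bigcup_iS_i$. Fix finitely many copies $K_i$ of $\Alt(5)$ generating $K$. For any finite quotient $Q$ into which $S$ injects, let $\alpha_1,\dots,\alpha_m$ be embeddings of $\Alt(5)$ into $K\wr\Alt(Q)$ whose images are the groups $\Alt(\bar S_i)$ and $K_i^{(1)}$. They are supported in $\bar S$. The sets $\bar v\bar S_i$ form a connected cover of $Q$, so the alternating groups on them generate $\Alt(Q)$. Hence the $V$-conjugates of the images of the $\alpha_j$ generate $K\wr\Alt(Q)$.

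Choose an involution $w\notin E^2$ which centralizes $P$, and put $R=P\cup wP$. This is a finite group with $R\cap E^2=P$. Next choose, one after the other, elements $g_1,\dots,g_m,h_1,\dots,h_m,c,c'$ of $V$ such that:
\begin{itemize}
\item[(1)] the sets $uxS$, with $u\in ER$ and $x$ in this list, are pairwise disjoint;
\item[(2)] $g_jh_j^{-1}rh_kS\cap Rg_lS=\emptyset$ for all $j,k,l$ and $r\in R$ with $(r,k)\ne(1,j)$.
\end{itemize}
Each of the finitely many conditions on the next element $x$ says that $x$ avoids a finite set, or that $x^{-1}yx$ avoids a finite set for some $y\ne1$. Since $V$ is ICC, the excluded elements form a finite union of cosets of subgroups of infinite index. Such a union is not all of $V$, by B.\ H.\ Neumann's lemma, \cite{Neu}. So the choice is possible.

Let $Q$ be a finite quotient of $V$ into which the union of $E$, $R$, $S$ and all the sets in (1) and (2) injects. Define $\gamma(k)=k^{(\bar c)}$ and
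\[
\beta(a,a')=\prod_{r\in R}\prod_{j=1}^m\big(rg_j\,\alpha_j(a)\,g_j^{-1}r^{-1}\big)\big(rh_j\,\alpha_j(a')\,h_j^{-1}r^{-1}\big),\qquad a,a'\in\Alt(5).
\]
The factors have disjoint supports, so $\beta$ is an embedding whose image commutes with $R$. If $v,v'\in E$ and $vP\ne v'P$, then $vR\cap v'R=\emptyset$. Thus, by (1), the groups listed in (ii) have pairwise disjoint supports, all of which miss $\bar P\bar c'$. They generate their direct product $\Lambda$, and $P$ normalizes $\Lambda$. Put $P'=\Lambda P$.

Since $\Lambda$ fixes the point $\bar c'$, an element $v\in V$ can lie in $\Lambda$ only if $\bar v=1$, and in $P'$ only if $\bar v\in\bar P$. Hence $\Lambda\cap E=\{1\}$, $P'\cap E=P$, and $w\notin P'$. The group $K$ has infinitely many involutions $k$, and for each of them $\prod_{p\in P}pk^{(\bar c')}p^{-1}$ is an involution centralizing $P'$. Together with Lemma~\ref{RAzero}, this proves (i) and (ii).

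For (iii), we compute in $W(V',P')$. The group $B$ commutes with $P'\supseteq\beta(B)$. So $b\mapsto\beta(b)b$ is a homomorphism, and its image commutes with $P$. Let $v\in E\setminus P$. Then $\beta(B)$ commutes with $v\beta(B)v^{-1}$ by (ii), and $B$ commutes with $vBv^{-1}$ because $v\notin P'$. Also $B$ commutes with $v^{\pm1}\beta(B)v^{\mp1}\le P'$. Thus all defining relations of $W_E(V,P)$ are preserved, and $\varphi$ exists.

As $w$ commutes with $\beta(B)$ and $w\notin P'$, the three groups $\beta(B)$, $B$ and $wBw^{-1}$ commute with one another. Hence
\[
[\varphi(b),w\varphi(b')w^{-1}]=\beta([b,b']),\qquad b,b'\in B.
\]
Since $B$ is perfect, the image of $\varphi$ contains $\beta(B)$, and therefore also $B$. Finally, put $v=g_jh_j^{-1}$. By (2), the only factor of $v\beta(1,a')v^{-1}$ whose support can meet that of $\beta(a,1)$ is $g_j\alpha_j(a')g_j^{-1}$. Therefore
\[
[\beta(a,1),v\beta(1,a')v^{-1}]=g_j\,\alpha_j([a,a'])\,g_j^{-1}.
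\]
So the image of $\varphi$ contains $V$ and the image of each $\alpha_j$, and hence it contains $V'$.
\end{proof}

\begin{proposition}\label{group}
Let $H\in\RA$. There are groups $H\le V\le G$, with $G$ finitely generated and amenable, which have the following properties.
\begin{itemize}
\item[(a)] Each nontrivial element of $V$ normally generates $V$, and normally generates $G$.
\item[(b)] For each finite $F\le V$ there are arbitrarily large $m$ and groups $F\le F'\le V$ with $F'\cong\Alt(m)$, such that $F$ acts freely on the $m$ letters.
\item[(c)] For each finite set $T\subseteq G$ and each finite group $C$, there is a copy of $C$ in $V$ such that the groups $gCg^{-1}$, $g\in T$, lie in $V$ and generate their direct product.
\item[(d)] For $\Gamma=G$ and for $\Gamma=V$, the group $\K_0(C^*(\Gamma))$ is torsion-free and $\K_1(C^*(\Gamma))=0$. Each class in $\K_0(C^*(V))$ comes from a finite subgroup of $V$.
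\end{itemize}
\end{proposition}

\begin{proof}
Choose $V_1\in\RA_0$ containing $H$, and put $P_1=\{1\}$ and $G_0=V_1*B$. By a \emph{word} we mean a word in a fixed finite symmetric generating set of $G_0$ which contains $1$ and generators of $V_1$. We construct admissible pairs $(V_n,P_n)$, windows $E_n$, and surjections
\[
G_0\to G_1\to G_2\to\cdots,\qquad G_n=W_{E_n}(V_n,P_n).
\]
Write $W_n=W(V_n,P_n)$. At stage $n$ we also attend to one class $x_n\in\K_*(C^*(G_{n-1}))$. All these $\K$-groups are countable, so we can arrange that every class in every $\K_*(C^*(G_m))$ has some $x_n$, $n>m$, as its image.

At the start of stage $n$ we have $(V_n,P_n)$ and a surjection $G_{n-1}\to W_n$; for $n=1$ it is the obvious one. Let $y_n\in\K_*(C^*(V_n))$ be the image of $x_n$ under $G_{n-1}\to W_n\to V_n$. By Kesten's criterion, there is $\ell_n\ge n$ such that the proportion of the words of length $2\ell_n$ which are trivial in $W_n$ is at least $(1-1/n)^{2\ell_n}$. Choose the window $E_n$ so large that:
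\begin{itemize}
\item[(A)] the map $G_{n-1}\to W_n$ lifts to a surjection $G_{n-1}\to G_n$, given by the same formulas on the generators;
\item[(B)] each word of length at most $2\ell_n$ which is trivial in $W_n$ is trivial in $G_n$;
\item[(C)] each word of length at most $n$ equals, in $G_n$, a product $v\prod_iv_ib_iv_i^{-1}$ with $v,v_i\in E_n$ and $b_i\in B$;
\item[(D)] if $x_n$ has odd degree or finite order, then $x_n$ and $y_n$ have the same image in $\K_*(C^*(G_n))$.
\end{itemize}
Conditions (A)--(C) involve only finitely many identities in $W_n$ and finitely many elements of $V_n$, so they hold for all large windows. The equality in (D) holds in $\K_*(C^*(W_n))$ by Lemma~\ref{wreathK}. It then holds for all large windows, because full group \Cs s and $\K$-theory commute with direct limits.

Apply Proposition~\ref{kill} to $y_n$, and embed the product of the resulting group with $\Sym(n)$ into a group $K\in\RA_0$. Apply Proposition~\ref{absorb} to $(V_n,P_n)$, $E_n$, $K$ and $C=\Sym(n)$. This gives $Q_n$, $\beta_n$, $\gamma_n$, the pair $(V_{n+1},P_{n+1})$, and a surjection $G_n\to W_{n+1}$. Stage $n$ is complete.

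Let $G=\varinjlim G_n$ and $V=\bigcup_nV_n$. The retractions $\rho_n\colon G_n\to V_n$ show that $V$ embeds into $G$. The group $G$ is a quotient of $G_0$, so it is finitely generated. By (B), the random walk on $G$ given by our generating set has spectral radius at least $1-1/n$ for all $n$. So $G$ is amenable. Each $v\in V_m$ is represented in $G_m$ by a word, so (C) gives $v\in E_n$ for all large $n$. In particular, every finite subset of $V$ injects into $Q_n$ for large $n$, and $|Q_n|\to\infty$.

(a). If $1\ne v\in V$, then $v$ has nontrivial image in $\Alt(Q_n)$ for all large $n$, so it normally generates $V_{n+1}$ by Lemma~\ref{RAzero}. The quotient of $G$ by the normal closure of $V$ is generated by the image of $B\le G_1$. This image is perfect, and it is abelian since $E_1\ne P_1$. Hence it is trivial.

(b). By Lemma~\ref{shapiro}, we can take for $F'$ a conjugate of $\Alt(Q_n)$ in $V_{n+1}$, for any large $n$.

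(c). Represent the elements of $T$ by words of length at most $\ell$. Take $n>2\ell$ so large that $C$ embeds into $\Sym(n)$. We first show that these words have distinct images under $\rho_n$. Let $u$ be a word of length at most $2\ell$ with $\rho_n(u)=1$. Write $u=v\prod_iv_ib_iv_i^{-1}$ in $G_{n-1}$, as in (C). Then $v\prod_iv_i\beta_{n-1}(b_i)v_i^{-1}=1$. By Proposition~\ref{absorb}(ii), we have $v=1$, and $\prod_iv_ib_iv_i^{-1}=1$ in $W_{n-1}$. So $u$ is trivial in $G$, by (B).

Now let $u$ represent an element of $T$, and write $u=v\prod_iv_ib_iv_i^{-1}$ in $G_n$, with $v=\rho_n(u)$ and the $v_i$ in $E_n$. In $G_{n+1}$ this becomes $v\prod_iv_i\beta_n(b_i)b_iv_i^{-1}$. The group $\gamma_n(C)$ commutes with each $v_i\beta_n(b_i)v_i^{-1}$, by Proposition~\ref{absorb}(ii). It commutes with each $v_ib_iv_i^{-1}$, because $v_i^{-1}\gamma_n(C)v_i\le P_{n+1}$. Hence $u\gamma_n(C)u^{-1}=v\gamma_n(C)v^{-1}$. For distinct $v\in E_n$, these subgroups of $V_{n+1}$ generate their direct product.

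(d). The inclusion $V_n\to V_{n+1}$ factors through $K\times Q_n$. So the image of $y_n$ in $\K_*(C^*(V_{n+1}))$ comes from a finite subgroup, and it is zero if $y_n$ has odd degree or finite order. Every class in every $\K_*(C^*(V_m))$ has some $y_n$ as its image, which proves the statements about $V$. A class in $\K_*(C^*(G))$ of odd degree or finite order is the image of some $x_n$ of the same kind. By (D) it is also the image of $y_n$, so it is zero.
\end{proof}

\section{The augmentation ideal}\label{sec:ideal}

In Lemma~\ref{ratio} and Propositions~\ref{simple}--\ref{Zstable}, let $V\le G$ be any amenable groups satisfying (a), (b) and (c) of Proposition~\ref{group}. Let $\tau$ be the canonical trace on $C^*(G)$, which is faithful. Let $I$ be the kernel of the trivial representation, and put $I(F)=I\cap C^*(F)$ for finite $F\le V$. Fix an involution $s\in V$, and put
\[
e=\tfrac12(1-s),\qquad A=eC^*(G)e=eIe .
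\]
We shall use (c) together with the following observation. If $T$ is invariant under left multiplication by a finite group $F\le V$, then $F$ and the groups $gCg^{-1}$, $g\in T$, generate a finite subgroup of $V$.

\begin{lemma}\label{ratio}
Let $F\le V$ be finite and let $\delta>0$. If $F'\cong\Alt(m)$ is as in \textup{(b)} and $m$ is large enough, then
\[
|\chi(x)/\chi(1)-\tau(x)|\le\delta\|x\|,\qquad x\in C^*(F),
\]
for every nontrivial irreducible character $\chi$ of $F'$. Consequently:
\begin{enumerate}
\item every nontrivial unitary representation of $G$ is faithful on $C^*(F)$;
\item if $p,q\in I(F)$ are projections and $\tau(p)<\tau(q)$, then $p\precsim q$ in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $f\ne1$ of $F$ is a product of $k$ disjoint cycles of length $r\ge2$, where $m=kr$. The bound of Fomin and Lulov, \cite{FL}, and Stirling's formula give
\[
|\chi(f)|\le\frac{k!\,r^k}{(m!)^{1/r}}\,\chi(1)^{1/r}\le3\,m^{(1-1/r)/2}\chi(1)^{1/r}
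\]
for each irreducible character $\chi$ of $\Sym(m)$. If $\chi$ is not linear and $m\ge5$, then $\chi(1)\ge m-1$. So $|\chi(f)|/\chi(1)=O(m^{-1/4})$, uniformly in $\chi$. For $k\ge2$ the conjugacy class of $f$ does not split in $\Alt(m)$, so the same estimate holds for the nontrivial irreducible characters of $\Alt(m)$. This proves the inequality.

By (a), a nontrivial representation of $G$ is nontrivial on $F'$, so it contains a nontrivial irreducible representation of $F'$. If $\delta<1/|F|$, the latter is nonzero on every nonzero projection of $C^*(F)$. This gives (i). For (ii), take $2\delta<\tau(q)-\tau(p)$ and compare ranks in each matrix summand of $I(F')$.
\end{proof}

\begin{proposition}\label{simple}
For each nonzero positive $a\in C^*(G)$, there are a finite group $F\le V$ containing $s$ and a nonzero projection $q\in I(F)$ with $q\precsim a$. The only ideals of $C^*(G)$ are $0$, $I$ and $C^*(G)$. In particular, $I$ and $G$ are simple.
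\end{proposition}

\begin{proof}
We may assume that $\tau(a)=1$. Choose $a'\in\C[G]$ with $\tau(a')=1$ and $\|a-a'\|<1/2$. Let $T=sT$ be a finite set containing $1$ and the support of $a'$. Apply (c) with $C=\{1,z\}$, and put
\[
p_g=\tfrac12(1-gzg^{-1}),\qquad q=p_1\prod_{g\in T\setminus\{1\}}(1-p_g).
\]
Then $q$ is a projection in $I(F)$, where $F$ is generated by $s$ and the $gzg^{-1}$, $g\in T$, and $\tau(q)=2^{-|T|}$. For $g\in T\setminus\{1\}$ we have $gqg^{-1}\le p_g$ and $q\le1-p_g$, so $qgq=0$. Hence $qa'q=q$ and $qaq\ge q/2$, which gives $q\precsim a$.

By Lemma~\ref{ratio}(i), no nontrivial representation of $G$ annihilates $q$, and so none annihilates $a$. Thus every nontrivial representation is faithful on $C^*(G)$, and the remaining statements follow.
\end{proof}

\noindent
The second half of the next proof adapts the argument for Bernoulli crossed products in \cite[Proposition~2.1]{ORS}.

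\begin{proposition}\label{trace}
The restriction of $2\tau$ is the only tracial state on $A$.
\end{proposition}

\begin{proof}
Let $\sigma$ be a tracial state on $A$. The formula $\sigma(xey)=\sigma(eyxe)$ extends it to a positive trace on the algebraic ideal of $C^*(G)$ generated by $e$. This ideal is dense in $I$, so it contains all projections of $I$.

Let $F\le V$ be a finite group containing $s$, and take $\delta$ and $F'$ as in Lemma~\ref{ratio}. On $I(F')$, the trace $\sigma$ is a positive combination of normalized nontrivial irreducible characters, of total weight $t$, say. Then $|\sigma(x)-t\tau(x)|\le t\delta\|x\|$ on $I(F)$. Taking $x=e$ and letting $\delta\to0$, we get $t\to2$. So $\sigma=2\tau$ on $I(F)$.

It remains to show that $\sigma(eh)=0$ for $h\in G\setminus\{1,s\}$. Apply (c) to a cyclic group $C$ and a finite set $T=sT$ containing $1$, $h$ and $hs$. Let $F$ be generated by $s$ and the groups $gCg^{-1}$, $g\in T$. Let $p_j$ be the minimal projections of the algebra of elements of $C^*(C\times sCs)$ which commute with $s$. They sum to $1$, commute with $e$, and have trace at most $2/|C|^2$. The sets $\{1,s\}$ and $\{h,hs\}$ are disjoint, so $r_j=p_j\,hp_jh^{-1}$ is a projection with $\tau(r_j)=\tau(p_j)^2$. Let $e_j\le e$ be the range projection of $er_j$ in $I(F)$. Then $\tau(e_j)\le\tau(r_j)$, and
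\[
|\sigma(eh)|=\Big|\sum_j\sigma(ep_jhp_j)\Big|=\Big|\sum_j\sigma(e_j\,er_jh\,e_j)\Big|\le\sum_j\sigma(e_j)\le2\sum_j\tau(p_j)^2\le\frac4{|C|^2}.
\]
Since $|C|$ can be arbitrarily large, $\sigma(eh)=0$.
\end{proof}

\begin{proposition}\label{Zstable}
The algebra $A$ is $\cZ$-stable.
\end{proposition}

\begin{proof}
The algebra $A$ is unital, simple, separable, nuclear and infinite-dimensional. By the theorem of Hirshberg and Orovitz, \cite[Theorem~4.1]{HO}, it suffices to prove the following. For each $n$ and each nonzero $a\in A_+$, there are completely positive contractive order zero maps $\theta\colon M_n\to A$ which satisfy $e-\theta(1)\precsim a$ and which commute, to any prescribed accuracy, with a prescribed finite subset of $A$.

Fix a finite set $S\subseteq G$ with $1\in S=S^{-1}=Ss$, and an integer $\ell\ge1$. Take $F$ and $q\precsim a$ as in Proposition~\ref{simple}, and put $\eta=\tau(q)/4$. We need two ingredients.

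First, there are a finite group $D$ and a $*$-homomorphism $\psi\colon M_n\to C^*(D)$ such that $\psi(1)$ has canonical trace greater than $1-\eta$. Indeed, $\Sym(n+1)$ has an irreducible representation of dimension $n$. So in a large power $D$ of this group, the irreducible representations of dimension divisible by $n$ carry almost all of the Plancherel measure.

Second, apply the Rokhlin lemma of Ornstein and Weiss, \cite{OW}, to the Bernoulli shift of $G$ on $\{\pm1\}^G$ with the uniform product measure. We obtain finitely many finite sets $L_i\subseteq G$ and measurable sets $Y_i$ such that the sets $gY_i$, $g\in L_i$, are pairwise disjoint as $(i,g)$ varies, their union has measure greater than $1-\eta$, and
\[
|\{g\in L_i:S^\ell g\subseteq L_i\}|\ge(1-\eta)|L_i| .
\]
After approximating the $Y_i$ by clopen sets and removing the overlaps, we may assume that they depend only on the coordinates in a finite set $T_0\ni1$. Define $f_i\colon G\to[0,1]$ by
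\[
f_i(g)=\tfrac1\ell\,\big|\{k\in\{1,\dots,\ell\}:S^kg\subseteq L_i\}\big| .
\]
Then $f_i(sg)=f_i(g)$, and $|f_i(tg)-f_i(g)|\le1/\ell$ for $t\in S$. If $f_i(g)>0$, then $Sg\subseteq L_i$.

Apply (c) to $C=D\times\{1,z\}$ and a finite set $T=FT$ containing all the sets $L_iT_0$. Let $F_1\le V$ be the finite group generated by $F$ and the $gCg^{-1}$, $g\in T$. Identify the coordinate function at $g\in T$ with $gzg^{-1}$. Then $Y_i$ corresponds to a projection $y_i$, the set $gY_i$ corresponds to $gy_ig^{-1}$ for $g\in L_i$, and the product measure corresponds to $\tau$. The maps $x\mapsto gy_i\psi(x)g^{-1}$, $g\in L_i$, are therefore $*$-homomorphisms with pairwise orthogonal ranges. Hence
\[
\phi(x)=\sum_i\sum_{g\in L_i}f_i(g)\,g\,y_i\psi(x)\,g^{-1}
\]
is a completely positive contractive order zero map from $M_n$ to $C^*(F_1)$. For $t\in S$, the element $t\phi(x)t^{-1}$ is given by the same sum with $f_i(t^{-1}g)$ in place of $f_i(g)$. So $\|[t,\phi(x)]\|\le\|x\|/\ell$, where the bracket is the additive commutator, and $\phi(x)$ commutes with $s$.

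Put $\theta(x)=e\phi(x)$. This is an order zero map into $A$ which commutes up to $\|x\|/\ell$ with $ete$ for all $t\in S$. The projection
\[
r=1-\sum_i\sum_{g:\,f_i(g)=1}g\,y_i\psi(1)\,g^{-1}
\]
commutes with $s$, dominates $1-\phi(1)$, and satisfies $\tau(r)\le1-(1-\eta)^3<\tau(q)$. Both $er$ and $q$ are projections in $I(F_1)$, so Lemma~\ref{ratio}(ii) gives
\[
e-\theta(1)\le er\precsim q\precsim a .
\]
Since $S$ and $\ell$ can be taken arbitrarily large, the proof is complete.
\end{proof}

\noindent
We use the classification theorem in the following form. It is the work of many authors; see \cite{GLN,EGLN,TWW,CETWW}, and \cite{CGSTW} for this formulation.

\begin{theorem}\label{classification}
Two unital, simple, separable, nuclear, $\cZ$-stable \Cs s in the UCT class are isomorphic if their invariants are isomorphic. The invariant consists of $\K_0$ with the class of the unit, $\K_1$, the tracial state space, and the pairing between $\K_0$ and the traces.
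\end{theorem}

\begin{corollary}\label{criterion}
Let $V\le G$ be amenable groups satisfying \textup{(a)}, \textup{(b)} and \textup{(c)}. Then $C^*(G)$ is AF if and only if $\K_1(C^*(G))=0$ and $\K_0(C^*(G))$ is torsion-free.
\end{corollary}

\begin{proof}
The conditions are clearly necessary. Assume that they hold. By Tu's theorem, \cite{Tu}, the algebra $C^*(G)$ satisfies the UCT. It is the unitization of $I$, and $I$ is stably isomorphic to its full corner $A$. So $A$ satisfies the UCT, $\K_1(A)=0$, and $\K_0(A)=\K_0(I)$ is torsion-free.

The map $2\tau_*\colon\K_0(A)\to\mathbb R$ has dense range, because the projections in the proof of Proposition~\ref{simple} have arbitrarily small positive trace. With the strict order given by this map, $\K_0(A)$ is a simple dimension group with a unique state. By the Effros--Handelman--Shen theorem, \cite{EHS}, there is a unital simple infinite-dimensional AF-algebra with this ordered $\K_0$-group and with order unit $[e]$. It is $\cZ$-stable, and by Proposition~\ref{trace} it has the same invariant as $A$. Proposition~\ref{Zstable} and Theorem~\ref{classification} show that $A$ is AF. Hence $I$ is AF, and so is its unitization.
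\end{proof}

\noindent
We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Let $H$ be a finitely generated, residually finite, amenable group. There are infinite simple amenable groups $V\le G$, with $H\le V$, such that:
\begin{enumerate}
\item $G$ is finitely generated, and $C^*(G)$ is an AF-algebra.
\item $C^*(V)\cong C^*(L)$ for a locally finite subgroup $L$ of $V$.
\item In both $C^*(G)$ and $C^*(V)$, the augmentation ideal is the only nontrivial ideal.
\item If $H$ is elementary amenable, then so is $V$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $V$ and $G$ from Proposition~\ref{group}. Conditions (a), (b) and (c) also hold for the pair $V\le V$. So Proposition~\ref{simple} and Corollary~\ref{criterion} apply to both groups. They give simplicity, (i), (iii), and the fact that $C^*(V)$ is AF.

(ii). We keep the notation of the proof of Proposition~\ref{group}. Enumerate the finite subgroups of $V$ as $\Phi_1,\Phi_2,\dots$, and put $F_1=\{1\}$. Given $F_k$, choose $n_k>n_{k-1}$ with $F_k\cup\Phi_k\subseteq E_{n_k}$. By Lemma~\ref{shapiro}, some conjugate $F_{k+1}$ of $\Alt(Q_{n_k})$ in $V$ contains $F_k$, and it also contains a conjugate of $\Phi_k$. Let $L=\bigcup_kF_k$. We show that the map $\K_0(C^*(L))\to\K_0(C^*(V))$ is an order isomorphism.

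It is surjective by Proposition~\ref{group}(d). By Lemma~\ref{shapiro}, the inclusion $F_l\le F_{l+1}$ is the composition
\[
F_l\le V_{n_l}\to Q_{n_l}\le\Alt(Q_{n_l})\cong F_{l+1}.
\]
A class from $F_k$ which vanishes in $\K_0(C^*(V))$ vanishes in $\K_0(C^*(V_{n_l}))$ for large $l$, and hence in $\K_0(C^*(F_{l+1}))$. So the map is injective.

Suppose that $x\in\K_0(C^*(F_k))$ has nonzero positive image in $\K_0(C^*(V))$. Then $\tau_*(x)>0$, and the trivial character is nonnegative on $x$. By Lemma~\ref{ratio}, every nontrivial irreducible character of $F_l$ is positive on $x$ when $l$ is large. So $x$ is positive in $\K_0(C^*(F_l))$. Thus we have an order isomorphism which preserves the class of the unit. Both algebras are AF, so they are isomorphic by Elliott's theorem, \cite{Ell}.

(iv). The group constructed in Lemma~\ref{acyclic} is elementary amenable if $N$ is. The other steps leading from $V_n$ to $V_{n+1}$ use only subgroups, finite products and wreath products with finite groups. So all the $V_n$ are elementary amenable.
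\end{proof}

\begin{remark}
The group $G$ cannot be chosen elementary amenable, and, if $H$ is elementary amenable, the group $V$ cannot be chosen finitely generated. Both statements follow from Scarparo's theorem, \cite{Sca}.
\end{remark}

\begin{remark}
Residual finiteness of $H$ is used in Lemma~\ref{acyclic} and in Propositions~\ref{kill} and~\ref{absorb}. We do not know whether every countable amenable group embeds into a group with an AF group \Cs. Nor do we know whether an infinite finitely presented group can have an AF group \Cs.
\end{remark}

\noindent
Applying Theorem~\ref{main} to $\Z$, and to Grigorchuk's group, which lies in $\RA$ but is not elementary amenable, we obtain the following.

\begin{corollary}
There is a finitely generated simple group which contains $\Z$ and whose group \Cs{} is AF, and in particular has real rank zero. The isomorphism class of $C^*(\Gamma)$ does not determine whether a countable group $\Gamma$ is locally finite, whether it is a torsion group, or whether it is elementary amenable.
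\end{corollary}

\end{document}
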